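# A short proof of the local CR embedding theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gong and Webster proved that a strictly pseudoconvex CR structure of dimension at least 7 and class $C^m$, with $m\ge4$ an integer or $\infty$, has a local CR embedding of class $C^\alpha$ for all $\alpha<m+\frac12$. We give a short, self-contained proof. It works for $m\ge2$, and for integer $m$ it reaches $\alpha=m+\frac12$. A separate final section extends the theorem to dimension 5.

## 1. Introduction

Complex vector fields $L_1,\dots,L_{n-1}$ near $0\in\mathbb R^{2n-1}$ define a *strictly pseudoconvex CR structure* if:

- the $L_j,\bar L_j$ are pointwise independent;
- each $[L_j,L_k]$ lies in the span of the $L_i$;
- the Levi form, $i[L_j,\bar L_k]$ modulo the $L_i$ and $\bar L_i$, is definite.

A *local CR embedding* is an embedding $Z$ of a neighbourhood of $0$ into $\mathbb C^n$ whose components have independent differentials and satisfy $L_jZ=0$.

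**Previous results.** For smooth structures, local embeddings were constructed by Kuranishi [K] when $2n-1\ge9$ and by Akahori [A] when $2n-1\ge7$. Catlin [C] gave another proof. Webster [W] found a simpler one, by a Nash–Moser iteration based on Henkin's local homotopy formula [H]. Ma and Michel [MM] reduced its loss of derivatives.

The best regularity result known to me is the theorem of Gong and Webster [GW1] stated in the abstract. They suggested that $m\ge2$ should suffice and that $\alpha=m+\frac12$ should be attainable.

In dimension 3 the theorem is false [N]. In dimension 5 it holds for smooth compact manifolds [B], but there is no local homotopy formula [NR], and to my knowledge the local problem has remained open.

**Theorem 1.** *Let $2n-1\ge7$ and $m\in[2,\infty]$. A strictly pseudoconvex CR structure with $C^m$ coefficients has a local CR embedding $Z$ onto a strictly pseudoconvex hypersurface of $\mathbb C^n$, with $Z\in C^\alpha$ for every non-integer $\alpha\le m+\frac12$.*

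This contains the main theorem of [GW1], including the case $m=\infty$, and confirms both suggestions. Sections 2–4 give the complete proof. Section 5 is not needed for it, and proves the following.

**Theorem 2.** *Theorem 1 also holds when $2n-1=5$.*

**What is simpler.** The proof in [GW1] reparametrizes and renormalizes the hypersurface at every step. It needs Hölder estimates for compositions and inverses, coupled recursions for low and high norms, and convergence of an infinite composition of maps. It also imports estimates of all orders for Henkin's operators from [GW2].

Our proof is still a Newton iteration with smoothing, but it uses none of these tools, for three reasons.

1. The coordinates and the vector fields stay fixed. Only the map $Z$ is corrected.
2. The $j$-th approximate solution has frequencies at most $\lambda_j=4^j\lambda_0$. The higher frequencies of its error then come only from the coefficients of $L$. Both existence and regularity follow from one recursion for the sup norm $\delta_j$ of the error:
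$$\delta_{j+1}\le C\lambda_j^{-1/8}\delta_j+C_r\lambda_j^{-r}\qquad(r\le m).$$
3. Only the lowest order estimate for Henkin's operators is needed. In suitable complex coordinates their kernels are explicit, and we derive both the formula and the estimate directly.

No result from the references is used in the proofs.

**Credit.** The Newton step is Webster's. The initial dilation and the four-term splitting with a commutator are adapted from [GW1]. The kernels are Henkin's, regularized as in Folland–Stein [FS], and their $\frac12$-estimate uses the Hardy–Littlewood argument. Fourier truncation in Newton's method goes back to Moser [M]. For dyadic scales and sharp regularity, see [BH]. Section 5 uses exponential weights in the manner of Carleman.

**Notation.** Put $N=n-1$ and $x=(\zeta,t)\in\mathbb C^N\times\mathbb R$. Let $U_r$ be the ball of radius $r$ about $0$, and $\|\cdot\|_r$ the $C^r$ norm on $\mathbb R^{2N+1}$. Repeated indices are summed from $1$ to $N$, and $a\cdot b=a_jb_j$. We write $LZ$ for the array $(L_jZ)$.

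Constants $C$, and those in $O(\cdot)$, depend only on $N$. Constants $C_r$ may also depend on $r$ and on a bound for $\|L\|_r$. The model embedding is
$$Z^0=(\zeta,w^0),\qquad w^0=\tfrac12|\zeta|^2+it .$$

## 2. Normalization

**Lemma 1.** *Let $\delta_*>0$. After a polynomial change of coordinates and a change of frame, the structure is given on $U_2$ by $C^m$ vector fields $L_j$ supported in $U_3$, with $\|L\|_2\le C$ independently of $\delta_*$, and*
$$L_j\bar\zeta_k=\delta_{jk},\qquad [L_j,L_k]=0,\qquad |LZ^0|\le\delta_*\quad\text{on }U_2 .$$

*Proof.* After a linear change of coordinates there is a frame
$$L_j=\partial_{\bar\zeta_j}+a_{jk}\partial_{\zeta_k}+b_j\partial_t,\qquad a(0)=0,\quad b(0)=0 .$$
Its brackets lie in its span and annihilate $\bar\zeta$, so they vanish. Write
$$b_j=s_{jk}\bar\zeta_k+(h_{jk}+\tfrac i2g_{jk})\zeta_k+O(|t|+|\zeta|^2)$$
with $h,g$ Hermitian. (The constant in this remainder depends on the structure.) Since $[L_j,L_k](0)=0$, the matrix $s$ is symmetric. Replacing $t$ by $t-\operatorname{Re}(s_{jk}\bar\zeta_j\bar\zeta_k)-h_{jk}\bar\zeta_j\zeta_k$ removes $s$ and $h$. The matrix $g$ is the Levi form at $0$. A complex linear change of $\zeta$, and possibly $t\mapsto-t$, makes it the identity.

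A non-isotropic dilation now replaces the coefficients by $a(r\zeta,r^2t)$ and $r^{-1}b(r\zeta,r^2t)$. As $r\to0$, the fields converge in $C^2(U_3)$ to $\partial_{\bar\zeta_j}+\frac i2\zeta_j\partial_t$, which annihilate $Z^0$. Take $r$ small and multiply by a fixed cutoff. ∎

## 3. The linear estimate

Fix a small $\eta>0$ depending only on $N$. A map $Z=(z,w)=Z^0+u$ is *admissible* if $u$ is smooth and $\|u\|_2\le\eta$.

Let $T_Z$ be the rank $N$ bundle of complex tangent vectors that annihilate $Z$. For a differential form $\phi$, let $|\phi|_Z$ be the pointwise norm of its restriction to $T_Z$. Put
$$D_\rho=D_\rho(Z)=\{x\in U_2:|w(x)|<\rho\}.$$
Since $|x|^2\le2|w^0|+|w^0|^2$, we have $D_1\subset U_{1.8}$.

**Proposition 2.** *Let $Z$ be admissible and $\delta,\gamma>0$.*

*(a) Let $N\ge2$. Let $\phi$ be a $C^1$ one-form with compact support in $U_2$, with $|\phi|_Z\le\delta$ and $|d\phi|_Z\le\gamma$. Then there is a smooth $v$ on $U_2$ with*
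$$\|v\|_{C^{1/2}(U_2)}\le C\delta,\qquad |\phi-dv|_Z\le C\gamma .$$

*(b) Let $N\ge3$, $s=2N+5$ and $0<3\sigma<\rho\le1$. Let $\theta$ be a $C^1$ one-form on $D_\rho$ with $|\theta|_Z\le\delta$ and $|d\theta|_Z\le\gamma$. Then there is $v\in C_c^\infty(U_2)$ with*
$$|v(x)-v(y)|\le C\delta\big(|x-y|^{1/2}+\sigma^{-s}|x-y|\big)\quad\text{for all }x,y,$$
$$|\theta-dv|_Z\le C\sigma^{-s}\gamma\quad\text{on }D_{\rho-3\sigma}.$$

### 3.1. Coordinates and kernels

Multiplying $u$ by a fixed cutoff equal to $1$ on $U_2$, we may assume that $u=0$ outside $U_3$ and $\|u\|_2\le C\eta$. We work on $U_6$.

Define a real function $\nu$ and a $\mathbb C^N$-valued function $p$ by
$$\operatorname{Re}\big[(1+i\nu)(dw-p\cdot dz)\big]=0. \tag{1}$$
At each point this is a square real linear system for $\nu$ and $(1+i\nu)p$. For $Z^0$ its unique solution is $\nu=0$, $p=\bar\zeta$. Hence $\nu$ and $p$ are well defined and smooth, and $\nu$ and $p-\bar\zeta$ are $O(\eta)$ in $C^1$.

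It follows that $dz_k,dp_k,dw$ form a basis of the complex one-forms. The dual vector fields $\partial_{z_k}$, $Y_k=\partial_{p_k}$, $\partial_w$ are uniformly bounded. They commute, because their brackets annihilate $z,p,w$. The $Y_k$ span $T_Z$. In the components $\phi_k=\phi(Y_k)$ and $g_{jk}=g(Y_j,Y_k)$, the restriction of $d$ to $T_Z$ is
$$(\bar\partial f)_k=Y_kf,\quad(\bar\partial\phi)_{jk}=Y_j\phi_k-Y_k\phi_j,\quad(\bar\partial g)_{ijk}=Y_ig_{jk}+Y_jg_{ki}+Y_kg_{ij}.$$

Let $dV$ be $dz_1\wedge\dots\wedge dz_N\wedge dp_1\wedge\dots\wedge dp_N\wedge dw$, multiplied by the constant that makes it Lebesgue measure when $Z=Z^0$. Its density is bounded. By Stokes' theorem, $\int(Xf)\,dV=0$ whenever $X$ is one of the dual fields and $f$ has compact support. So we can integrate by parts as in ordinary coordinates.

For the rest of this section, unprimed functions are evaluated at $x$ and primed functions at $y$. Primed fields act in $y$. Integrals are taken against $dV(y)$ unless another measure is shown. For $0<\varepsilon\le1$ put
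$$a=z-z',\qquad b=p-p',\qquad c=w-w',$$
$$A=\varepsilon+c-p'\cdot a,\qquad B=\varepsilon-c+p\cdot a .$$
The fields $Y_k,Y_k'$ annihilate $a$ and $c$, and
$$Y_kA=Y_k'B=0,\qquad Y_kB=a_k,\qquad Y_k'A=-a_k,\qquad A+B=2\varepsilon+a\cdot b. \tag{2}$$

We claim that
$$C^{-1}|B|\le|A|\le C|B|,\qquad |x-y|^2+|b|^2+\varepsilon\le C|B|, \tag{3}$$
$$\int_{U_6}|B|^{-N-1/2}dy\le C,\qquad\int_{U_6}|B|^{-N-3/2}dy\le C\varepsilon^{-1/2}. \tag{4}$$

Put $A_0=A-\varepsilon$ and $B_0=B-\varepsilon$. By (1), the function $x\mapsto\operatorname{Re}[(1+i\nu')A_0]$ vanishes together with its gradient at $x=y$. Its Hessian is within $O(\eta)$ of that of $\frac12|\zeta|^2$. Therefore
$$\operatorname{Re}A_0\ge\tfrac12|\zeta-\zeta'|^2-C\eta\big(|x-y|^2+|A_0|\big).$$
Also $A_0=i(t-t')+O(|\zeta-\zeta'|+\eta|x-y|)$ and $|A_0|\le C$. Hence $|x-y|^2\le C(|\zeta-\zeta'|^2+|A_0|)$, and for small $\eta$ we get
$$\operatorname{Re}A_0\ge\tfrac14|\zeta-\zeta'|^2-\tfrac12|A_0|.$$
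This implies $|x-y|^2\le C|A_0|$ and $|A|\ge\frac12(|A_0|+\varepsilon)$. The same holds for $B$, since $B_0(x,y)=A_0(y,x)$. As $b=O(|x-y|)$ and $A_0+B_0=O(|x-y|^2)$, we obtain (3).

Now fix $x$. On the set $\{y:|B_0|\le\tau\}$ we have $|\zeta-\zeta'|\le C\tau^{1/2}$. Since $\partial_{t'}\operatorname{Im}B_0=1+O(\eta)$, for each $\zeta'$ the variable $t'$ lies in an interval of length $C\tau$. So this set has volume at most $C\tau^{N+1}$. Summing over dyadic $\tau\ge\varepsilon$ gives (4).

### 3.2. An approximate identity

Put $Jf=\int2\varepsilon A^{-N}B^{-2}f'$. We show that there is $\kappa>0$, depending only on $N$, such that for every $f\in C_c^1(U_2)$,
$$Jf\to\kappa f\quad\text{uniformly on }U_2\text{ as }\varepsilon\to0. \tag{5}$$

Fix $\psi\in C_c^\infty(U_6)$ equal to $1$ on $U_5$. By (3) and (4), $|Jf-fJ\psi|\le C\varepsilon^{1/2}\|f\|_1$. It remains to evaluate $J\psi$.

Let $R$ be any member of the frame $\partial_{z_k}$, $\partial_w$, $Y_k+z_k\partial_w$. Then $R+R'$ annihilates $A$ and $B$, so integration by parts gives $RJ\psi=JR\psi$. This is $O(\varepsilon)$ on $\overline{U_4}$, because $R\psi=0$ on $U_5$. Hence $J\psi=J\psi(x_0)+O(\varepsilon)$ on $U_2$, where $x_0$ is a point with $|x_0|=4$.

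On the unit ball about $x_0$ we have $Z=Z^0$ and $\psi=1$. So, up to $O(\varepsilon)$, the number $J\psi(x_0)$ is the integral of the model kernel over $\mathbb R^{2N+1}$.

In the model, $A=\bar B=\varepsilon+\frac12|a|^2+i\tau$ with $\tau$ real, and $y\mapsto(a,\tau)$ preserves volume. Integrating in $\tau$ by residues gives
$$\iint2\varepsilon A^{-N}\bar A^{-2}\,d\tau\,da=2\pi N\int_{\mathbb C^N}\frac{2\varepsilon\,da}{(2\varepsilon+|a|^2)^{N+1}}=:\kappa .$$
This is positive, and independent of $\varepsilon$ by scaling. This proves (5).

### 3.3. Proof of (a)

Define
$$P\phi=\int A^{-N}B^{-1}b_j\phi_j',\qquad(Qg)_k=\frac1{N-1}\int A^{1-N}B^{-2}b_jg_{jk}' .$$
By (2),
$$Y_kP\phi=\int A^{-N}B^{-2}\big(B\phi_k'-a_kb_j\phi_j'\big).$$
Since $Y_k'(b_jA^{1-N})=A^{-N}\big((N-1)a_kb_j-\delta_{jk}A\big)$, integration by parts gives
$$(Q\bar\partial\phi)_k=\int A^{-N}B^{-2}\big((A-a\cdot b)\phi_k'+a_kb_j\phi_j'\big).$$
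Add these and use $A+B-a\cdot b=2\varepsilon$. With $J$ acting on components, we get
$$J\phi=\bar\partial P\phi+Q\bar\partial\phi. \tag{6}$$

By (3), the kernels of $P$ and $Q$ are $O(|B|^{-N-1/2})$. By (4), both operators are therefore bounded in the sup norm, uniformly in $\varepsilon$.

The first derivatives in $x$ and $\varepsilon$ of the kernel of $P=P_\varepsilon$ are $O(|B|^{-N-3/2})$. So
$$|\nabla P_\varepsilon\phi|+|\partial_\varepsilon P_\varepsilon\phi|\le C\delta\varepsilon^{-1/2}.$$
Consider two points at distance $r\le1$. If $r\le\varepsilon$, the gradient bound shows that the values of $P_\varepsilon\phi$ there differ by at most $C\delta r^{1/2}$. If $r>\varepsilon$, apply this to $P_r\phi$ and use $|P_r\phi-P_\varepsilon\phi|\le C\delta r^{1/2}$. Thus
$$\|P\phi\|_{C^{1/2}(U_2)}\le C\delta. \tag{7}$$
By (5), (6) and (7), the function $v=\kappa^{-1}P\phi$ proves (a) once $\varepsilon$ is small enough. ∎

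### 3.4. Proof of (b)

Choose cutoffs $\chi,\tilde\chi$, functions of $|w|$ with gradients $O(1/\sigma)$, such that:

- $\chi$ is supported in $D_\rho$ and equals $1$ on $D_{\rho-\sigma}$;
- $\tilde\chi$ is supported in $D_{\rho-2\sigma}$ and equals $1$ on $D_{\rho-3\sigma}$.

Put $\phi=\chi\theta$ and $g=\bar\partial\chi\wedge\theta$. Then $\bar\partial\phi=\chi\bar\partial\theta+g$ and $\bar\partial g=-\bar\partial\chi\wedge\bar\partial\theta$. Hence $|g|\le C\delta/\sigma$ and $|\bar\partial g|\le C\gamma/\sigma$. We must deal with the term $Qg$ in (6).

For $x\in D_{\rho-2\sigma}$ and $y\in\operatorname{supp}d\chi$ we have $|c|\ge\sigma$. By (3), it follows that $|A|,|B|\ge\sigma^2/C$. Put
$$H=(N-1)^{-1}c^{-1}A^{1-N}B^{-2},$$
and define on $D_{\rho-2\sigma}$
$$P_1g=\int HB\,p_ip_j'g_{ij}',\qquad(Eg)_k=\varepsilon\int H(p_j+p_j')g_{jk}',$$
$$(Q_1\bar\partial g)_k=\frac1{N-2}\int HA\,p_ip_j'(\bar\partial g)_{ijk}' .$$
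We have $(Qg)_k=\int Hc\,b_jg_{jk}'$, and by (2),
$$Y_kP_1g=-\int H\big(Bp_j'g_{jk}'+a_kp_ip_j'g_{ij}'\big).$$
Using $c+\varepsilon=A+a\cdot p'$ and $B+c-\varepsilon=a\cdot p$, we find
$$(Qg+\bar\partial P_1g+Eg)_k=\int H\Big[Ap_ig_{ik}'-p_ip_j'\big(a_ig_{jk}'+a_jg_{ki}'+a_kg_{ij}'\big)\Big]. \tag{8}$$

The right side equals $(Q_1\bar\partial g)_k$. To see this, integrate by parts in $Q_1\bar\partial g$, using
$$Y_l'(p_j'A^{2-N})=A^{1-N}\big(\delta_{jl}A+(N-2)a_lp_j'\big).$$
The terms containing $a_l$ give the second part of (8). The terms containing $\delta_{jl}$ give the first part, because
$$-(g_{ik}'+Ng_{ki}'+g_{ik}')=(N-2)g_{ik}'.$$

Substituting into (6), we obtain on $D_{\rho-2\sigma}$
$$J\phi=\bar\partial(P\phi-P_1g)+Q(\chi\bar\partial\theta)+Q_1\bar\partial g-Eg. \tag{9}$$
The kernels of $P_1$, $Q_1$ and $E/\varepsilon$ are $O(\sigma^{-2N-3})$. So is the $x$-gradient of the kernel of $P_1$. Therefore
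$$|\nabla(\tilde\chi P_1g)|\le C\sigma^{-s}\delta,\qquad|Q_1\bar\partial g|\le C\sigma^{-s}\gamma,\qquad|Eg|\le C\varepsilon\sigma^{-s}\delta .$$
By (5), (7) and (9), the function $v=\kappa^{-1}\tilde\chi\,(P\phi-P_1g)$ proves (b) once $\varepsilon$ is small enough. ∎

## 4. Proof of Theorem 1

### 4.1. The error is almost closed

Let $L$ be as in Lemma 1 and let $Z$ be admissible. The forms $dz_k,d\bar\zeta_k,dw$ are a basis on $U_3$. So there are unique vector fields $\tilde L_j$ with $\tilde L_jZ=0$ and $\tilde L_j\bar\zeta_k=\delta_{jk}$, and they span $T_Z$. Their coefficients are smooth functions of $\nabla Z$. After a cutoff outside $U_2$, we have $\|\tilde L\|_1\le C$.

For a component $f$ of $Z$, put $\theta=(L_jf)\,d\bar\zeta_j$. Then on $U_2$,
$$\theta(\tilde L_j)=L_jf,\qquad|L-\tilde L|\le C|LZ|,\qquad|d\theta|_Z\le C|LZ|\,|\nabla LZ|. \tag{10}$$
The second statement holds because $L_j-\tilde L_j$ annihilates $\bar\zeta$ and sends $Z$ to $L_jZ$. For the third, integrability gives $d\theta(L_j,L_k)=[L_j,L_k]f=0$. Replacing $L$ by $\tilde L$ changes this by at most $C|L-\tilde L|\,|d\theta|$.

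### 4.2. Smoothing

Fix a Schwartz function $K$ whose Fourier transform is $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Let $S_\lambda$ be convolution with $K_\lambda(x)=\lambda^{2N+1}K(\lambda x)$. The integral of $K$ is $1$ and its higher moments vanish. So Taylor's formula gives
$$\|(1-S_\lambda)f\|_0\le C_r\lambda^{-r}\|f\|_r. \tag{11}$$
We say that $u$ has *frequency at most $\lambda$* if it is a Schwartz function whose Fourier transform is supported in $\{|\xi|\le\lambda\}$. From now on, $r$ is any finite number in $[2,m]$.

**Lemma 3.** *Let $\lambda\ge4$.*

*(i) If $Z=Z^0+u$ is admissible and $u$ has frequency at most $\lambda/2$, then $\|(1-S_\lambda)LZ\|_0\le C_r\lambda^{-r}$.*

*(ii) Let $v\in C_c^\infty(U_2)$ satisfy $|v(x)-v(y)|\le\omega(1+\lambda|x-y|)$. Then for all integers $k\ge1$ and all vector fields $X$,*
$$\|S_\lambda v\|_k\le C(k)\lambda^k\omega,\qquad\|S_\lambda Xv-XS_\lambda v\|_0\le C\|X\|_1\,\omega .$$

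*Proof.* (i) For $LZ^0$, use (11). The rest is a sum of terms $\ell\,\partial u$, where $\ell$ is a coefficient of $L$. The product $(S_{\lambda/4}\ell)\,\partial u$ has frequency at most $\lambda$, so $1-S_\lambda$ annihilates it. The remainder $(\ell-S_{\lambda/4}\ell)\,\partial u$ is bounded by $C_r\lambda^{-r}$, by (11).

(ii) Since $v$ vanishes outside $U_2$, we have $\|v\|_0\le C\lambda\omega$. For $k\ge1$,
$$\nabla^kS_\lambda v(x)=\int\nabla^kK_\lambda(x-y)\,\big(v(y)-v(x)\big)\,dy,$$
which gives the first bound. For $X=\ell\,\partial$, the commutator equals
$$-\int\partial_y\big[K_\lambda(x-y)(\ell(y)-\ell(x))\big]\,\big(v(y)-v(x)\big)\,dy.$$
This gives the second bound, since $\int(|K_\lambda|+|y||\nabla K_\lambda|)(1+\lambda|y|)\,dy\le C$. ∎

### 4.3. One step

**Lemma 4.** *Let $\lambda$ be large, depending only on $N$. Let $\sigma=\lambda^{-1/(8s)}$ and $\frac1{10}\le\rho\le\frac15$. Suppose that $Z=Z^0+u$ is admissible, that $u$ has frequency at most $\lambda/2$, and that*
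$$\delta:=\sup_{D_\rho(Z)}|LZ|\le\lambda^{-7/4}.$$
*Then there is $v\in C_c^\infty(U_2;\mathbb C^n)$ such that $Z_+=Z-S_\lambda v$ satisfies*
$$\|Z_+-Z\|_k\le C(k)\lambda^{k-1/2}\delta\qquad(k=1,2,\dots), \tag{12}$$
$$|LZ_+|\le C\lambda^{-1/8}\delta+C_r\lambda^{-r}\quad\text{on }D_{\rho-5\sigma}(Z_+). \tag{13}$$

*Proof.* If $\delta=0$, take $v=0$. Otherwise write $S=S_\lambda$. Since $u=Su$, we have $\|u\|_3\le C\lambda$, and hence $\|LZ\|_2\le C\lambda$. Taylor's formula on balls of radius $\lambda^{-3/2}$ gives
$$|\nabla LZ|\le C(\lambda^{3/2}\delta+\lambda^{-1/2})\le C\lambda^{-1/4}\quad\text{on }D_{\rho-\sigma}.$$

By (10), Proposition 2(b) applies on $D_{\rho-\sigma}$ to the form $\theta$ of each component of $Z$, with $\gamma=C\lambda^{-1/4}\delta$. As $\sigma^{-s}=\lambda^{1/8}$, we obtain $v$ such that
$$\begin{gathered}\|\tilde L\|_1\le C,\qquad|v(x)-v(y)|\le C\lambda^{-1/2}\delta\,(1+\lambda|x-y|),\\ |L-\tilde L|\le C\delta\quad\text{and}\quad|LZ-\tilde Lv|\le C\lambda^{-1/8}\delta\quad\text{on }D_{\rho-4\sigma}.\end{gathered} \tag{14}$$

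Lemma 3(ii) gives (12). In particular, $\|Z_+-Z\|_0$ and $\lambda^{-1/2}$ are both much smaller than $\sigma$. So for $x\in D_{\rho-5\sigma}(Z_+)$, the ball of radius $\lambda^{-1/2}$ about $x$ lies in $D_{\rho-4\sigma}(Z)$. At such a point we estimate the four terms of
$$LZ_+=(1-S)LZ+S(LZ-\tilde Lv)+(S\tilde L-\tilde LS)v+(\tilde L-L)Sv .$$

By Lemma 3, the first term is at most $C_r\lambda^{-r}$ and the third is at most $C\lambda^{-1/2}\delta$. By (12) and (14), the fourth is at most $C\lambda^{1/2}\delta^2\le C\lambda^{-5/4}\delta$.

For the second term, use a cutoff at scale $\lambda^{-1/2}$ to write $K_\lambda=K'+K''$. Here $K'$ is supported in $\{|y|\le\lambda^{-1/2}\}$, and since $K$ is Schwartz,
$$\|K'\|_{L^1}\le C,\qquad\|K''\|_{L^1}+\|\nabla K''\|_{L^1}\le C_r\lambda^{-r}.$$
By (14), $K'$ contributes at most $C\lambda^{-1/8}\delta$. For $K''$, move $\tilde L$ off $v$ by integration by parts and use $\|LZ\|_0+\|v\|_0\le C$. Its contribution is at most $C_r\lambda^{-r}$. This proves (13). ∎

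### 4.4. Iteration

Put $\lambda_j=4^j\lambda_0$, $\rho_0=\frac15$ and $\rho_{j+1}=\rho_j-5\lambda_j^{-1/(8s)}$. We take $\lambda_0$ large, depending only on $N$. In particular, all $\rho_j\ge\frac1{10}$. Apply Lemma 1 with $\delta_*=\lambda_0^{-7/4}$. Since $\|L\|_2\le C$, the constant $C_2$ depends only on $N$.

Start from $Z_0=Z^0$, and apply Lemma 4 repeatedly to get $Z_j=Z^0+u_j$. Let $\delta_j$ be the supremum of $|LZ_j|$ on $D_{\rho_j}(Z_j)$. The hypotheses of the lemma persist:

- $u_{j+1}$ has frequency at most $2\lambda_j=\lambda_{j+1}/2$.
- By (12), $\|u_{j+1}\|_2\le C\sum_i\lambda_i^{-1/4}\le\eta$.
- By (13) with $r=2$, $\delta_{j+1}\le C\lambda_j^{-15/8}\le\lambda_{j+1}^{-7/4}$.

Hence $u_j$ converges in $C^2$ to some $u$ with $\|u\|_2\le\eta$. The map $Z=Z^0+u$ satisfies $LZ=0$ on $\{|w^0|<\frac1{20}\}$. Being $C^1$-close to $Z^0$, it is an embedding whose components have independent differentials. It carries the given CR structure to that of its image, which is therefore strictly pseudoconvex.

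It remains to prove regularity. For each finite $r\in[2,m]$, (13) gives
$$\lambda_{j+1}^r\delta_{j+1}\le4^rC\lambda_j^{-1/8}\,(\lambda_j^r\delta_j)+4^rC_r .$$
The factor $4^rC\lambda_j^{-1/8}$ tends to $0$, so $\lambda_j^r\delta_j$ is bounded.

Let $\alpha=k+\vartheta\le m+\frac12$, with $k\ge1$ an integer and $0<\vartheta<1$. Choose $r\ge\alpha-\frac12$. By (12), there is a constant $C'$ independent of $j$ such that
$$\|u_{j+1}-u_j\|_k\le C'\lambda_j^{-\vartheta},\qquad\|u_{j+1}-u_j\|_{k+1}\le C'\lambda_j^{1-\vartheta}.$$
So $u\in C^k$, and
$$|\nabla^ku(x)-\nabla^ku(y)|\le C''\sum_j\lambda_j^{-\vartheta}\min(1,\lambda_j|x-y|)\le C'''|x-y|^\vartheta .$$
Thus $Z\in C^\alpha$. The construction did not depend on $r$ or $\alpha$, so the same $Z$ has all the stated regularity, also when $m=\infty$. This proves Theorem 1. ∎

## 5. Dimension five

Let $N=2$. Proposition 2(b) is no longer available, so cutting off creates an error that we cannot remove. We damp it instead with a holomorphic exponential weight. The size of the error then varies strongly over the domain, so we smooth at a variable scale. This gives existence, and Section 4 then gives regularity.

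**Proposition 5.** *If $\delta_*$ in Lemma 1 is small enough, there are admissible maps $Z_j^*$ converging in $C^1$ to a map $Z^*$, with $LZ_j^*\to0$ uniformly on $D_{1/4}(Z^*)$.*

*Proof.* **Weights.** For admissible $Z$, put $W=w-w^2/4$ and $h=\operatorname{Re}W$. On $U_2$ we have $h\ge\frac14|x|^2-C\eta$. So the part of $U_2$ where $h<\frac12$ lies in $U_{3/2}$.

For $j\ge j_0$, with $j_0$ a large absolute constant, set
$$\sigma_j=j^{-5/4},\qquad\rho_j=\tfrac13+\sum_{i\ge j}\sigma_i<\tfrac12,\qquad\Lambda_j(h)=\exp\big(j+j^{3/2}(\rho_j-h)\big).$$
Then
$$\log\frac{\Lambda_{j+1}(h)}{\Lambda_j(h)}=1-j^{1/4}+\big((j+1)^{3/2}-j^{3/2}\big)(\rho_{j+1}-h). \tag{15}$$

We construct admissible maps $Z_j^*$, with associated functions $h_j$, such that on $\Omega_j=\{x\in U_2:h_j<\rho_j\}$,
$$|LZ_j^*|\le\Lambda_j(h_j)^{-7/4},\qquad|\nabla^3Z_j^*|\le\Lambda_j(h_j)^{5/4}. \tag{16}$$
For small $\delta_*$ we can start with $Z_{j_0}^*=Z^0$.

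Given $Z=Z_j^*=Z^0+u$, write $h,\sigma,\Omega$ for $h_j,\sigma_j,\Omega_j$. Put $\Lambda=\Lambda_j(h)$ and $\Lambda_+=\Lambda_{j+1}(h)$. We write $F_1\lesssim F_2$ for $F_1\le e^{C\sqrt j}F_2$. On $\Omega$ the following hold:

- $\Lambda\ge e^j$, so a factor $e^{C\sqrt j}$ is smaller than any fixed positive power of $\Lambda$ once $j_0$ is large.
- By (15), $\Lambda\lesssim\Lambda_+\lesssim\Lambda$.
- By (15), $\Lambda_+/\Lambda\le e^{1-j^{1/4}}$ where $h\ge\rho_{j+1}$.
- $\log\Lambda$ and $\log\Lambda_+$ have gradients $O(j^{3/2})$.

**Correction.** Let $\chi$ be a function of $h$, equal to $1$ for $h\le\rho_j-\sigma/2$ and to $0$ for $h\ge\rho_j-\sigma/4$, with $|\nabla\chi|\le C/\sigma$. Extend it by zero outside $U_2$.

By (16) and Taylor's formula on balls of radius $\Lambda^{-3/2}$, we have $|\nabla LZ|\le C\Lambda^{-1/4}$ on $\operatorname{supp}\chi$. So the forms $\theta$ of (10) satisfy $|d\theta|_Z\le C\Lambda^{-2}$ there.

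The function
$$G=\exp\Big(\tfrac74\big(j+1+(j+1)^{3/2}(\rho_{j+1}-W)\big)\Big)$$
has modulus $\Lambda_+^{7/4}$. It is holomorphic in $w$, so $dG$ vanishes on $T_Z$. Hence $\phi=\chi G\theta$ satisfies $|\phi|_Z\lesssim1$ and
$$|d\phi|_Z\le C\chi\Lambda_+^{7/4}\Lambda^{-2}+C|\nabla\chi|(\Lambda_+/\Lambda)^{7/4}\le e^{C\sqrt j-j/4}+Cj^{5/4}e^{-j^{1/4}}\le\frac1j .$$
Apply Proposition 2(a) to $\phi$, for each component of $Z$, and call the solution $v_0$. Put $v=\chi G^{-1}v_0$. Then $\|v_0\|_{C^{1/2}(U_2)}\lesssim1$, and
$$|LZ-\tilde Lv|\le Cj^{-1}\Lambda_+^{-7/4}\quad\text{where }h<\rho_j-\sigma/2. \tag{17}$$

**Smoothing.** Fix an even function $\beta\in C_c^\infty(U_1)$ with $\beta\ge0$ and $\int\beta=1$. Extend $\log\Lambda$ by the constant $j$ outside $\Omega$. Mollify it with $\beta$ at scale $j^{-2}$, and call the result $\log\mu$.

Then $\mu\ge e^j$ everywhere, and $\frac12\le\mu/\Lambda\le2$ on $\Omega$. The derivatives of $\log\mu$ of orders one to three are $\lesssim1$. Since $\chi G^{-1}$ and its gradient are $\lesssim\mu^{-7/4}$,
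$$|v|\lesssim\mu^{-7/4},\qquad|v(y)-v(x)|\lesssim\mu(x)^{-9/4}\quad\text{for }|y-x|\le1/\mu(x). \tag{18}$$

Define
$$T_y(x)=x-y/\mu(x),\qquad Mf=\int\beta(y)\,f\circ T_y\,dy,\qquad Z_{j+1}^*=M(Z-v).$$
The operator $M$ fixes affine functions. Its kernel is $\mu(x)^5\beta(\mu(x)(x-y))$, whose $x$-derivatives of order $k\le3$ are $O(\mu^{5+k})$. Subtracting from $v$ its value at $x$, and from $Z$ its first order Taylor polynomial at $x$, we get
$$|\nabla^kMv|\lesssim\mu^{k-9/4}\quad(k=1,2,3),\qquad|\nabla^3MZ|\le C\mu. \tag{19}$$

Next, $MZ^0-Z^0$ is a constant vector times $\mu^{-2}$. Also $\|T_y-\mathrm{id}\|_2\lesssim e^{-j}$ for $|y|\le1$. As $\beta$ is a probability density, $\|Mu\|_2\le\|u\|_2+e^{C\sqrt j-j}$. With (18) and (19), this gives
$$\|Z_{j+1}^*-Z^0\|_2\le\|u\|_2+e^{-j/5},\qquad\|Z_{j+1}^*-Z\|_1\lesssim e^{-j}. \tag{20}$$
The first inequality keeps all the maps admissible. The second shows that $\Omega_{j+1}\subset\{h<\rho_j-3\sigma/4\}$, and that $\Lambda_{j+1}(h_{j+1})$ is within a factor $2$ of $\Lambda_+$. By (19), the bound on $\nabla^3Z_{j+1}^*$ in (16) follows.

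**The new error.** On $\Omega_{j+1}$ we estimate the terms of
$$LZ_{j+1}^*=(LM-ML)Z+M(LZ-\tilde Lv)+(M\tilde L-\tilde LM)v+(\tilde L-L)Mv .$$
By (17), the second term is at most $Cj^{-1}\Lambda_+^{-7/4}$. By (10), (16) and (19), the fourth is $\lesssim\mu^{-3}$.

For the other two, let $X$ be a vector field with coefficient vector $\ell$. Then
$$(XM-MX)f(x)=\int\beta(y)\,\nabla f(T_yx)\cdot V(y)\,dy,$$
$$V(y)=\ell(x)-\ell(T_yx)-(X\mu^{-1})(x)\,y .$$

Take $X=L$ and $f=Z$. Then $V$ is a linear function of $y$ of size $\lesssim\mu^{-1}$, plus $O(\mu^{-2})$. Also $\nabla Z(T_yx)=\nabla Z(x)+O(\mu^{-1})$. Since $\beta$ is even, the first term is $\lesssim\mu^{-2}$.

Take $X=\tilde L$ and $f=v$. Then $|V|+|\nabla_yV|\lesssim\mu^{-1}$, and $\nabla v(T_yx)=-\mu\nabla_y[v(T_yx)-v(x)]$. Integrating by parts and using (18), we see that the third term is $\lesssim\mu^{-9/4}$.

Altogether,
$$|LZ_{j+1}^*|\le Cj^{-1}\Lambda_+^{-7/4}+e^{C\sqrt j}\Lambda^{-2}\le\Lambda_{j+1}(h_{j+1})^{-7/4}\quad\text{on }\Omega_{j+1}.$$
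This completes the induction.

By (20), the maps converge in $C^1$ to some $Z^*=(z^*,w^*)$. For large $j$ we have $h_j<\frac13$ on $D_{1/4}(Z^*)$, so $|LZ_j^*|\le e^{-j}$ there by (16). ∎

**Proof of Theorem 2.** We first check that Proposition 2(b) holds for $N=2$ when $\theta=df$ with $f$ smooth. In (8), the alternating expression in three indices vanishes. The remaining kernel $HAp_i=c^{-1}B^{-2}p_i$ is annihilated by the $Y_l'$, and $g=-\bar\partial(f\bar\partial\chi)$. So the right side of (8) is zero, by integration by parts. The proof in §3.4 then goes through without the term $Q_1\bar\partial g$.

Take $\delta_*\le\lambda_0^{-7/4}$ small enough for Proposition 5. Repeat §§4.3–4.4, with every domain $D_\rho(\cdot)$ replaced by $D_\rho(Z^*)$. Only the construction of $\tilde L$ and $v$ satisfying (14) has to change.

Given $Z$ and $\delta>0$ as in Lemma 4, let $\tilde L$ be the fields of §4.1 for the map $Z_i^*$. Take $i$ so large that, on $D_{1/4}(Z^*)$,
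$$|w_i^*-w^*|\le\sigma/2,\qquad|L-\tilde L|\le\delta/\lambda .$$
For each component $f$ of $Z$, we then have $|df|_{Z_i^*}\le C\delta$ on $D_{\rho-\sigma/2}(Z_i^*)$. Apply the exact case of Proposition 2(b) on this domain, to the map $Z_i^*$, with $\theta=df$ and $\gamma=\delta/\lambda$. The resulting $v$ satisfies (14), with $D_{\rho-4\sigma}=D_{\rho-4\sigma}(Z^*)$. The rest of the proof is unchanged. ∎
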